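\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}

\theoremstyle{remark}
\newtheorem*{rema}{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[One circle distinguishes toric manifolds]
{One circle is necessary and sufficient to distinguish toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Masuda showed that a toric manifold is determined up to equivariant
homeomorphism by its equivariant cohomology algebra for the whole acting
torus. We prove that the equivariant cohomology ring for a single generic
circle is enough, and that together with the first Chern class it determines
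the variety. We also prove that the circle cannot be removed: in every complex
dimension at least three there are projective toric manifolds which are
homotopy equivalent but not homeomorphic. This settles the cohomological
rigidity problem in complex dimension three, the last open dimension, and
answers in the negative the questions of Masuda and Suh on homotopy types and
Pontryagin classes.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{toric manifold} of complex dimension $n$ is a compact smooth toric
variety $X$ for the torus $T=(\C^*)^n$. Let $K=(S^1)^n$ be the maximal compact
subgroup of $T$. Every closed subgroup $G$ of $T$ gives a graded ring
\[
H^*_G(X)=H^*(EG\times_G X),
\]
which is an algebra over $H^*(BG)$. Coefficients are integers unless others
are shown. The smaller $G$ is, the less this ring knows about $X$, and we ask
how small $G$ can be if the ring is still to determine $X$.

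The case $G=T$ is the subject of Masuda's paper \cite{masu08}. He proved that
the algebra $H^*_T(X)$ determines the simplicial complex of the fan of $X$
and, up to sign, each primitive ray vector. Hence it determines $X$ up to
$K$-equivariant homeomorphism. Theorem 1.1 of \cite{masu08} claims an
isomorphism of varieties, but for that conclusion the equivariant first Chern
class must be preserved as well, as is explained in \cite[Section 2]{hkm22}.

We show that $T$ can be replaced by a circle, and the algebra by the ring.
A circle subgroup $S$ of $K$ acts on the tangent space at each point of $X^T$
with $n$ integer weights. We call $S$ \emph{generic} for $X$ if, at each point
of $X^T$, every weight has absolute value at least $3$ and no weight divides
another. When $n\ge2$, almost every circle is generic (Lemma~\ref{dense}).

\begin{theo}\label{main}
Let $X$ and $X'$ be toric manifolds with compact tori $K$ and $K'$. Let
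$S\subset K$ be a circle which is generic for $X$, and let $S'\subset K'$ be
any circle.
\begin{enumerate}
\item $H^*_S(X)$ and $H^*_{S'}(X')$ are isomorphic as graded rings if and only
if there are a homeomorphism $\phi\colon X\to X'$ and an isomorphism
$\gamma\colon K\to K'$ such that $\gamma(S)=S'$ and $\phi(gx)=\gamma(g)\phi(x)$
for all $g\in K$ and $x\in X$.
\item There is a graded ring isomorphism which sends $c_1^S(X)$ to
$c_1^{S'}(X')$ if and only if there is such a pair $(\phi,\gamma)$ in which
$\phi$ is an isomorphism of varieties.
\end{enumerate}
\end{theo}

Since $H^*_S(X)=H^*_T(X)\otimes_{H^*(BT)}H^*(BS)$, this contains the corrected
form of Masuda's theorem. The closest earlier results for smaller tori are
those of Franz and Yamanaka \cite{fr-ya19}, who recover a GKM graph from its
equivariant cohomology, and of Holm, Kessler and Tolman \cite{hkt24}, who
prove equivariant cohomological rigidity for Hamiltonian circle actions in
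real dimension four.

There remains the trivial group. The question whether the ring $H^*(X)$
determines $X$ up to homeomorphism is raised in \cite{masu08} and
\cite[Problem 1]{ma-su08}, and is known as the \emph{cohomological rigidity
problem}. The answer is affirmative for $n\le2$ \cite{ma-su08}, for Bott
manifolds \cite{chj25}, and for toric Fano manifolds with $n\le4$
\cite{hkm22,choi26}. Recently Fu, Gong, Ivanov and Li \cite{fgil26} found
counterexamples for every $n\ge4$, and left the case $n=3$ open. Their
manifolds are told apart by their homotopy types. Masuda and Suh also asked
whether homotopy equivalent toric manifolds are homeomorphic, and whether
some, or even every, isomorphism between the cohomology rings of two toric
manifolds preserves the Pontryagin classes
\cite[Problems 1, 5 and 6]{ma-su08}. Our second theorem answers all of these
questions.

\begin{theo}\label{counter}
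For every $n\ge3$ there are two projective toric manifolds of complex
dimension $n$ which are homotopy equivalent, but such that no graded
isomorphism between their cohomology rings preserves the first Pontryagin
class. In particular, they have isomorphic cohomology rings and are not
homeomorphic.
\end{theo}

Thus the least rank of a subtorus needed to determine toric manifolds up to
homeomorphism is zero for $n\le2$ and one for every $n\ge3$. Our threefolds
are explicit and have Picard number $29$. They are resolutions of a single
toric orbifold whose cohomology ring has an involution that moves the first
Pontryagin class. This involution interchanges the local data at two singular
points of the same type, and we resolve these two points in different ways.

For the diffeomorphism type of a threefold, on the other hand, any circle
will do.

\begin{theo}\label{three}
Let $X$ and $X'$ be toric manifolds of complex dimension three, and let
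$S\subset K$ and $S'\subset K'$ be arbitrary circles. If $H^*_S(X)$ and
$H^*_{S'}(X')$ are isomorphic as graded algebras over $H^*(BS)$, for some
identification of $S$ with $S'$, then $X$ and $X'$ are diffeomorphic.
\end{theo}

Section 2 describes what the ring $H^*_S(X)$ records about the weights, and
Section 3 contains the proof of Theorem~\ref{main}. In Section 4 we collect
facts on the cubic forms of toric threefolds. Theorems~\ref{counter}
and~\ref{three} are proved in Sections 5 and 6. Sections 4 and 5 can be read
on their own. In Section 7 we turn to quasitoric manifolds, for which one
homotopy type can contain arbitrarily many homeomorphism types.

\section{Equivariant cohomology and weights}

Let $X$ be a toric manifold of complex dimension $n$, let $N$ be the lattice
of one-parameter subgroups of $T$, and let $N^*$ be its dual. We write
$X_1,\dots,X_m$ for the invariant prime divisors, $v_1,\dots,v_m\in N$ for the
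corresponding primitive ray vectors, and $\Sigma$ for the simplicial complex
of the fan. For $I\in\Sigma$ the intersection $X_I=\bigcap_{i\in I}X_i$ is a
toric manifold, which we call a \emph{face} of $X$; we include
$X_\emptyset=X$. The ring $H^*(X)$ is torsion free and is generated by the
classes $x_i$ of the $X_i$, and there is an exact sequence
\begin{equation}\label{exact}
0\to N^*\to\Z^m\to H^2(X)\to0,
\end{equation}
where $u\in N^*$ goes to $(\langle u,v_i\rangle)_i$ and the $i$-th basis
vector goes to $x_i$. See \cite{cls11} for these facts.

A circle $S\subset K$ is given by a primitive vector $v\in N$, which also
fixes a generator $t$ of $H^2(BS)$. For $p\in X^T$ put
$I(p)=\{i\mid p\in X_i\}$. The weights $w_{p,i}$ of $S$ at $p$ are given by
\[
v=\sum_{i\in I(p)}w_{p,i}v_i .
\]

\begin{lemm}\label{dense}
If $n\ge2$, the vectors which give generic circles have density one among the
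primitive vectors of $N$.
\end{lemm}

\begin{proof}
The weights at $p$ are the coordinates of $v$ in a basis of $N$. So in a ball
of radius $R$ there are only $O(R^{n-1}\log R)$ lattice points for which a
weight at $p$ has absolute value at most $2$ or divides another weight at $p$.
The set $X^T$ is finite, and the primitive vectors have density $1/\zeta(n)>0$
in $N$.
\end{proof}

Let $\tau_i\in H^2_S(X)$ be the equivariant Poincar\'e dual of $X_i$. Then
$c_1^S(X)=\sum\tau_i$. The ring $H^*_S(X)$ is the quotient of the face ring of
$\Sigma$, with a variable $t$ adjoined, by the relations
\begin{equation}\label{linear}
\langle u,v\rangle t=\sum_{i=1}^m\langle u,v_i\rangle\tau_i\qquad(u\in N^*);
\end{equation}
compare \cite[Section 2]{masu08}. We write $\xi|Z$ for the restriction of a
class $\xi$ to $Z$. The following facts are standard consequences of the
Leray--Hirsch theorem and the localization theorem \cite{hsia75}.

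\begin{prop}\label{standard}
Let $Z$ be a face of $X$ and let $p\in X^T$.
\begin{enumerate}
\item $H^*_S(Z)$ is a free $\Z[t]$-module with $H^*_S(Z)/(t)=H^*(Z)$, and the
restriction $H^*_S(X)\to H^*_S(Z)$ is surjective.
\item The restriction $H^*_S(Z)\to H^*_S(Z^S)$ is injective, and it becomes
bijective when the nonzero elements of $\Z[t]$ are inverted.
\item $\tau_i|p=w_{p,i}t$ for $i\in I(p)$, and $\tau_i|p=0$ otherwise. The
classes $\tau_i$ with $i\notin I(p)$, together with $t$, form a basis of
$H^2_S(X)$.
\end{enumerate}
\end{prop}

We denote by $J_Z$ the kernel of the restriction in (1). For $q\in X^T$ and
an integer $\ell\ge0$ put
\[
F_\ell(q)=X_I,\qquad\text{where } I=\{i\in I(q)\mid \ell\nmid w_{q,i}\}.
\]
The faces $F_0(q)$ are the connected components of $X^S$. For $p,q\in X^T$
define an integer $d(p,q)\ge0$ by
\[
\{\,\xi|q\ \mid\ \xi\in H^2_S(X),\ \xi|p=0\,\}=d(p,q)\,\Z t .
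\]

\begin{lemm}\label{gcd}
We have $d(p,q)=\gcd\{w_{q,i}\mid i\in I(q)\setminus I(p)\}$. Consequently
$p\in F_\ell(q)$ if and only if $\ell$ divides $d(p,q)$.
\end{lemm}

\begin{proof}
By Proposition~\ref{standard}(3), the classes of degree two which vanish at
$p$ are spanned by the $\tau_i$ with $i\notin I(p)$. Restricting these to $q$
gives the formula. The point $p$ lies in $F_\ell(q)$ exactly when every
$i\in I(q)$ with $\ell\nmid w_{q,i}$ belongs to $I(p)$, which gives the second
statement.
\end{proof}

Objects attached to a second pair $(X',S')$ will carry a prime, except that
we write $t$ for the generator of $H^2(BS')$ too.

\begin{lemm}\label{comp}
Let $f\colon H^*_S(X)\to H^*_{S'}(X')$ be a graded ring isomorphism. Then
$\dim X=\dim X'$, and there is a bijection $F\mapsto F'$ from the components
of $X^S$ to those of $(X')^{S'}$ such that $f(J_F)=J_{F'}$ and
$\dim F=\dim F'$. Moreover there are signs $\delta_F$ with
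\begin{equation}\label{value}
f(\xi)|p'=\delta_F\,\xi|p\qquad(\xi\in H^2_S(X),\ p\in F,\ p'\in F').
\end{equation}
In particular $d(p',q')=d(p,q)$ whenever $p',q'$ lie in the components
corresponding to those of $p,q$.
\end{lemm}

\begin{proof}
Let $\mathfrak p_F$ be the kernel of the restriction to a point of $F$. The
quotient by $\mathfrak p_F$ is $\Z[t]$, so $\mathfrak p_F$ is prime. By
Proposition~\ref{standard}(2), the intersection of these ideals consists of
nilpotent elements, and for each $F$ there is a class $\eta_F$ which restricts
to a nonzero element of $\Z[t]$ on $F$ and to zero on the other components.
Hence the $\mathfrak p_F$ are distinct and are exactly the minimal primes of
$H^*_S(X)$. Define $F'$ by $f(\mathfrak p_F)=\mathfrak p_{F'}$. The induced
graded automorphism of $\Z[t]$ sends $t$ to $\pm t$, which gives
(\ref{value}).

Next we have
\[
J_F=\{\xi\mid \xi\eta=0\text{ for some }\eta\notin\mathfrak p_F\}.
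\]
Indeed $J_F\eta_F=0$. Conversely, if $\eta\notin\mathfrak p_F$, then $\eta|F$
is a nonzero element of $\Z[t]$ plus a nilpotent element, so it is not a zero
divisor in $H^*_S(F)=H^*(F)[t]$. Therefore $f(J_F)=J_{F'}$. The statements on
dimensions follow because the graded group $H^*_S(Z)$ determines the Betti
numbers of a face $Z$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Call $p,q\in X^T$ \emph{adjacent} if $I(p)\cap I(q)$ has $n-1$ elements. This
makes $X^T$ a connected $n$-regular graph, in which $q$ has one neighbour $p$
with $I(q)\setminus I(p)=\{i\}$ for each $i\in I(q)$. The subgraph induced on
$X_i^T$ is the graph of the toric manifold $X_i$, so it is connected and
$(n-1)$-regular. The description of the neighbours also shows that
$X_i^T\ne X_j^T$ for $i\ne j$.

\begin{lemm}\label{conn}
The subgraph induced on $X^T\setminus X_i^T$ is nonempty and connected.
\end{lemm}

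\begin{proof}
Let $U\subset N\otimes\R$ be the complement of the union of the maximal cones
containing $v_i$. That union is stable under adding positive multiples of
$v_i$ and does not contain $-v_i$. So the open set $U$ is star-shaped about
$-v_i$, and it stays connected when the cones of codimension at least two are
removed. The maximal cones which meet $U$ are exactly those not containing
$v_i$, and the lemma follows.
\end{proof}

The ``if'' parts of Theorem~\ref{main} are clear. For the rest of this section
let $S$ be generic and let $f\colon H^*_S(X)\to H^*_{S'}(X')$ be a graded ring
isomorphism. Since $X^S=X^T$, Lemma~\ref{comp} shows that $S'$ has isolated
fixed points. So its weights are nonzero, and we have a bijection
$p\mapsto p'$ between the fixed points of the two tori which preserves $d$.

\begin{lemm}\label{graph}
The bijection $p\mapsto p'$ is an isomorphism of graphs.
\end{lemm}

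\begin{proof}
Fix $q$ and order the set $D=\{d(p,q)\mid p\ne q\}$ by divisibility. By
Lemma~\ref{gcd}, the numbers $|w_{q,i}|$ are the values at the neighbours of
$q$, and every element of $D$ divides one of them. So every maximal element of
$D$ is the absolute value of a weight at $q$. For the same reason it is the
absolute value of a weight at $q'$.

By genericity the $n$ numbers $|w_{q,i}|$ are distinct and maximal. Hence they
are also the absolute values of the $n$ weights at $q'$. If $p'$ is adjacent
to $q'$, it follows that $d(p,q)=|w_{q,i}|$ for some $i$. Genericity and
Lemma~\ref{gcd} then force $I(q)\setminus I(p)=\{i\}$, so $p$ is adjacent to
$q$. Both graphs are $n$-regular, so we are done.
\end{proof}

\begin{lemm}\label{Thom}
After renumbering the divisors of $X'$, we have $\Sigma'=\Sigma$ and
$f(\tau_i)=\epsilon_i\tau_i'$ with $\epsilon_i=\pm1$.
\end{lemm}

\begin{proof}
Fix $i$ and put $\xi=f(\tau_i)$ and $A=\{p'\mid p\in X_i^T\}$. By
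(\ref{value}), $\xi$ vanishes at the fixed points outside $A$. Choose such a
point $p'$. By Proposition~\ref{standard}(3) we can write
$\xi=\sum_j a_j\tau'_j$ so that the set $B=\{j\mid a_j\neq0\}$ is disjoint
from $I(p')$. It is nonempty, since $\xi\ne0$.

Suppose that $q',r'\notin A$ are adjacent and that $B\cap I(q')=\emptyset$.
If $I(r')\setminus I(q')=\{k\}$, then $0=\xi|r'=a_kw_{r',k}t$, so that
$B\cap I(r')=\emptyset$. By Lemmas~\ref{conn} and~\ref{graph}, $B$ is
therefore disjoint from $I(q')$ for every $q'\notin A$.

So for $j\in B$ the fixed points of $X'_j$ lie in $A$. They form an
$(n-1)$-regular subgraph of the connected $(n-1)$-regular graph $A$, and hence
fill $A$. It follows that $B$ has a single element $j=j(i)$. Since $\tau_i$
belongs to a basis of $H^2_S(X)$, we have $a_j=\pm1$. Finally, the map
$i\mapsto j(i)$ is injective and sends $I(p)$ into, hence onto, $I(p')$ for
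every $p$. So it is an isomorphism from $\Sigma$ to $\Sigma'$.
\end{proof}

We can now finish the proof. By (\ref{value}), $f(t)|p'=\delta_pt$. If $p$ and
$q$ are adjacent, the class $f(t)-\delta_pt$ vanishes at $p'$ and restricts to
$(\delta_q-\delta_p)t$ at $q'$. As $d(p',q')=d(p,q)\ge3$, we get
$\delta_p=\delta_q$. The graph is connected, so $f(t)=\pm t$ by
Proposition~\ref{standard}(2).

The passage from the classes $\tau_i$ to the ray vectors follows
\cite{masu08}. Modulo $t$, the map $f$ gives an isomorphism
$H^2(X)\to H^2(X')$ with $x_i\mapsto\epsilon_ix_i'$. By (\ref{exact}) the sign
change $(\epsilon_i)$ of $\Z^m$ carries $N^*$ onto $(N')^*$, so there is an
isomorphism $\gamma\colon N\to N'$ with
\[
\gamma(v_i)=\epsilon_iv_i'\qquad\text{for all }i.
\]
Applying $f$ to (\ref{linear}) gives $\gamma(v)=\pm v'$. Now $X$ is
$K$-equivariantly homeomorphic to a quotient of
$K\times\operatorname{Cone}(\Sigma)$ which is defined by $\Sigma$ and the
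circle subgroups of the $v_i$, and so does not depend on the signs of the
$v_i$; see \cite[Theorem 1.1]{fran10} and \cite[Section 2]{hkm22}. This
proves (1).

If $f$ also preserves the equivariant first Chern class, then the sum of the
$x_i'$ with $\epsilon_i=-1$ is zero. By (\ref{exact}) some $u\in(N')^*$ takes
the value $1$ on those $v_i'$ and $0$ on the others. The fan is complete, so
$u=0$ and every $\epsilon_i$ is $1$. Thus $\gamma$ is an isomorphism of fans,
which proves (2).

\begin{rema}
Some condition on $S$ is needed. Take the Hirzebruch surfaces with ray vectors
$(1,0)$, $(0,1)$, $(-1,a)$, $(0,-1)$ for $a=0,2$, and take $v=(1,-1)$. The two
rings are the quotients of the same face ring by
$\tau_1+\tau_2\mp\tau_3-\tau_4$, so they are isomorphic. But $K$ has two
isotropy circles on the first surface and three on the second.
\end{rema}

\section{Cubic forms and star subdivisions}

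For a closed oriented smooth $6$-manifold $M$ and $\xi\in H^2(M;\Q)$ put
\[
C(\xi)=\int_M\xi^3,\qquad P(\xi)=\int_Mp_1(M)\,\xi .
\]
We use the following part of the classification of simply connected
$6$-manifolds due to Wall \cite{wall66}, Jupp \cite{jupp73} and \v Zubr
\cite{zubr88}; see also \cite[Section 1]{ok-va95}.

\begin{prop}\label{wall}
Let $M$ and $M'$ be closed oriented simply connected smooth $6$-manifolds with
torsion free homology and $H^3=0$. Let $\Phi\colon H^2(M)\to H^2(M')$ be an
isomorphism which preserves $C$ and $w_2$. If $\Phi$ preserves $P$, then $M$
and $M'$ are diffeomorphic. If $\Phi$ preserves $P$ modulo $48$, then they are
homotopy equivalent.
\end{prop}

When the cohomology rings are generated in degree two, as they are throughout
this paper, the condition on $w_2$ is automatic. This follows from Poincar\'e
duality and Wu's formula $w_2\xi\eta\equiv\xi^2\eta+\xi\eta^2\pmod 2$.

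Now let $Y$ be the toric variety of a complete simplicial fan in $\R^3$, with
primitive ray vectors $v_i$. The ring $H^*(Y;\Q)$ is generated by the classes
$x_i$ of the invariant divisors, subject to the Stanley--Reisner relations and
the linear relations $\sum\langle u,v_i\rangle x_i=0$. If $v_i,v_j,v_k$ span a
cone, then $\int x_ix_jx_k=1/|\det(v_i,v_j,v_k)|$. See
\cite[Chapter 12]{cls11}. We put
\[
C(\xi)=\int_Y\xi^3,\qquad P(\xi)=\int_Y\xi\sum_ix_i^2 .
\]
If $Y$ is smooth, then $p_1(Y)=\sum x_i^2$, so this agrees with the previous
definition.

Let $k,a_1,a_2,a_3$ be pairwise coprime positive integers. We say that a cone
with ray vectors $v_1,v_2,v_3$ has \emph{type} $\frac1k(a_1,a_2,a_3)$ if
$|\det(v_1,v_2,v_3)|=k$ and
\begin{equation}\label{center}
v_0=\frac{a_1v_1+a_2v_2+a_3v_3}{k}\in N .
\end{equation}
Then $N$ is generated by $v_0,\dots,v_3$ subject to the one relation
(\ref{center}), and $v_0$ is primitive. A cone has many types: the triple may
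be replaced by any pairwise coprime positive triple which is congruent modulo
$k$ to a unit multiple of it. Once a type is chosen, to \emph{subdivide} the
cone means to take the star subdivision at $v_0$. This leaves the other cones
unchanged and preserves projectivity \cite[Proposition 11.1.6]{cls11}. The
three new cones have determinants $a_1,a_2,a_3$, and by (\ref{center}) their
types can be read off from the triples
\begin{equation}\label{rule}
\begin{gathered}
(-k,a_2,a_3)\bmod a_1,\qquad (a_1,-k,a_3)\bmod a_2,\\
(a_1,a_2,-k)\bmod a_3 .
\end{gathered}
\end{equation}

\begin{lemm}\label{blowup}
Let $\tilde Y\to Y$ be given by the subdivision at (\ref{center}), let $E$ be
the class of the new divisor, and put $a_i=0$ for $i>3$. Then
$H^2(\tilde Y;\Q)=H^2(Y;\Q)\oplus\Q E$, the product of the two summands is
zero, and the divisor of $v_i$ in $\tilde Y$ has class
$\tilde x_i=x_i-\frac{a_i}{k}E$. The forms $C$ and $P$ of $\tilde Y$ restrict
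to those of $Y$, and
\[
C(E)=\frac{k^2}{a_1a_2a_3},\qquad
P(E)=\frac{k^2+a_1^2+a_2^2+a_3^2}{a_1a_2a_3}.
\]
\end{lemm}

\begin{proof}
The class $x_i$ corresponds to the piecewise linear function which is $1$ on
$v_i$ and $0$ on the other ray vectors of $Y$. Its value at $v_0$ is $a_i/k$,
so $x_i$ pulls back to $\tilde x_i+\frac{a_i}kE$. The new divisor is contracted
to a point, so $x_iE=0$. Hence
\[
\frac1{a_3}=\int\tilde x_1\tilde x_2E=\frac{a_1a_2}{k^2}\,C(E)
\]
and
\[
E^2+\sum\tilde x_i^2=\sum x_i^2+\frac{k^2+a_1^2+a_2^2+a_3^2}{k^2}E^2 .
\]
The remaining statements follow.
\end{proof}

The following table lists the subdivisions that we need. Its middle column is
obtained from (\ref{rule}), after reordering the ray vectors and multiplying by
units.
\begin{equation}\label{table}
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|c}
\text{type}&\text{singular cones produced}&k^2+\sum a_i^2\\ \hline
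\frac1{43}(2,5,11)&\frac12(1,1,1),\ \frac15(1,1,3),\ \frac1{11}(1,2,5)&1999\\
\frac1{11}(1,2,5)&\frac12(1,1,1),\ \frac15(1,2,3)&151\\
\frac18(1,1,5)&\frac15(1,1,2)&91\\
\frac17(1,1,5)&\frac15(1,1,3)&76\\
\frac15(3,1,4)&\frac13(1,1,1),\ \frac14(1,1,3)&51\\
\frac15(1,2,3)&\frac12(1,1,1),\ \frac13(1,1,2)&39\\
\frac15(1,1,3)&\frac13(1,1,1)&36\\
\frac15(1,1,2)&\frac12(1,1,1)&31\\
\frac14(1,1,3)&\frac13(1,1,2)&27\\
\frac13(1,1,2)&\frac12(1,1,1)&15\\
\frac13(1,1,1)&\text{none}&12\\
\frac12(1,1,1)&\text{none}&7
\end{array}
\end{equation}
Starting from a cone of any listed type and subdividing repeatedly as the
table indicates, we arrive at nonsingular cones. We call this the
\emph{resolution} of that type. Note that $\frac15(3,1,4)$ does not occur in
the middle column, and that $51$ is the only number in the table which is
divisible by $17$.

\section{Proof of Theorem~\ref{counter}}

Let $N=\Z^3$, let $v_1,v_2,v_3$ be the standard basis, and put
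\[
v_4=(-8,11,3),\qquad v_5=(1,-2,1),\qquad v_6=(1,-5,-1).
\]
Consider the eight cones obtained by choosing one vector from each of the
pairs $\{v_1,v_4\}$, $\{v_2,v_5\}$, $\{v_3,v_6\}$. We write $ijk$ for the cone
spanned by $v_i,v_j,v_k$. The third column below gives a lattice point which
exhibits a type of each singular cone. The last column is used in
Lemma~\ref{fan}.
\begin{equation}\label{cones}
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|l|l}
\text{cone}&|\det|&\text{lattice point}&\text{vertex}\\ \hline
123&1&&(0,0,0)\\
126&1&&(0,0,7)\\
135&2&\frac12(v_1+v_3+v_5)&\frac12(0,1,0)\\
156&7&\frac17(v_5+v_6+5v_1)&\frac17(0,8,9)\\
234&8&\frac18(v_2+v_3+5v_4)&\frac18(1,0,0)\\
456&43&\frac1{43}(2v_4+5v_5+11v_6)&\frac1{43}(122,84,3)\\
\sigma_+=345&5&\frac15(v_5+2v_4+3v_3)&\frac15(13,9,0)\\
\sigma_-=246&5&\frac15(v_6+2v_4+3v_2)&\frac15(22,0,57)
\end{array}
\end{equation}

\begin{lemm}\label{fan}
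These are the maximal cones of the fan of a projective toric variety $Y$.
\end{lemm}

\begin{proof}
Consider the polyhedron defined by $\langle u,v_i\rangle\ge-b_i$, where
$(b_1,\dots,b_6)=(0,0,0,1,1,7)$. The point in the last column of row $ijk$
satisfies the inequalities $i,j,k$ with equality and the other three strictly.
So it is a simple vertex, and each of its three edges ends at another of the
eight points. The graph of a pointed polyhedron is connected, so there are no
other vertices and no unbounded edges. Thus the polyhedron is a polytope, and
its normal fan has the given maximal cones.
\end{proof}

Both $\sigma_+$ and $\sigma_-$ have type $\frac15(1,2,3)$. So the linear map
\[
\theta\colon\quad v_5\mapsto v_6,\qquad v_4\mapsto v_4,\qquad v_3\mapsto v_2
\]
is an automorphism of $N$ with $\theta(\sigma_+)=\sigma_-$. The cone
$\sigma_+$ also has type $\frac15(3,1,4)$, because
\begin{equation}\label{special}
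\tfrac15(3v_5+v_4+4v_3)=(-1,1,2)\in N .
\end{equation}
Let $\mathcal A$ and $\mathcal B$ be the resolutions of $\sigma_+$ of types
$\frac15(1,2,3)$ and $\frac15(3,1,4)$. We define projective toric manifolds
$X$ and $X'$ as follows. For both of them, the cones $135$, $156$, $234$, $456$
receive the same resolutions, of the types shown in (\ref{cones}). On the two
remaining singular cones we use
\begin{align*}
X&:\quad \mathcal B\text{ on }\sigma_+,\quad\theta(\mathcal A)\text{ on }\sigma_-;\\
X'&:\quad \mathcal A\text{ on }\sigma_+,\quad\theta(\mathcal B)\text{ on }\sigma_- .
\end{align*}
In each case $1+3+3+10+4+5=26$ rays are added, so the Picard number is $29$.

We first compute the cohomology of $Y$. Put $V=H^2(Y;\Q)$ and let
$\Lambda\subset V$ be the subgroup generated by $x_1,\dots,x_6$. The linear
relations are
\[
x_1=8x_4-x_5-x_6,\quad x_2=-11x_4+2x_5+5x_6,\quad x_3=-3x_4-x_5+x_6 .
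\]
Put $e=4x_1+16x_4+x_6$, $\alpha=x_4$ and $\beta=x_1$. Then
\begin{equation}\label{classes}
\begin{aligned}
x_1&=\beta,&\qquad x_4&=\alpha,\\
x_2&=3e-43\alpha-14\beta,&x_5&=-e+24\alpha+3\beta,\\
x_3&=2e-43\alpha-7\beta,&x_6&=e-16\alpha-4\beta,
\end{aligned}
\end{equation}
so $e,\alpha,\beta$ is a basis of $\Lambda$.

\begin{lemm}\label{cubic}
We have $P(e)=24$ and
\[
C(re+y\alpha+z\beta)=3r^2\Bigl(\frac y5-z\Bigr)-\frac{y^3}{1720}+\frac{z^3}{14}.
\]
\end{lemm}

\begin{proof}
The Stanley--Reisner relations are $x_1x_4=x_2x_5=x_3x_6=0$. Put
\[
g=e^2+344\alpha^2+14\beta^2,\qquad h=e(5\alpha+\beta).
\]
Modulo $x_1x_4=\alpha\beta$, expanding (\ref{classes}) gives
\[
-x_2x_5=3g-23h,\qquad x_3x_6=2g-15h .
\]
So the relations are $\alpha\beta=g=h=0$. They imply
\begin{gather*}
e\alpha^2=e\beta^2=e^3=0,\qquad e^2\beta=-5e^2\alpha,\\
e^2\alpha=-344\alpha^3,\qquad e^2\beta=-14\beta^3 .
\end{gather*}
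Since $x_1x_2x_3=6e^2\beta+98\beta^3=14\beta^3$ has integral $1$, the
integrals of $\beta^3$, $e^2\beta$, $e^2\alpha$, $\alpha^3$ are $\frac1{14}$,
$-1$, $\frac15$, $-\frac1{1720}$. This gives $C$. It also gives
$\int e(re+y\alpha+z\beta)^2=2r(\frac y5-z)$. Applying this to
$x_2,x_3,x_5,x_6$, we find $P(e)=\frac15(162-32-18+8)=24$.
\end{proof}

Let $\iota$ be the involution of $V$ which sends $e$ to $-e$ and fixes
$\alpha$ and $\beta$. It preserves $\Lambda$ and $C$. It does not preserve
$P$, but it preserves $P$ modulo $48$ on $\Lambda$. We shall extend it to an
isomorphism $H^2(X)\to H^2(X')$.

Repeated use of Lemma~\ref{blowup} gives a decomposition
\begin{equation}\label{split}
H^2(X;\Q)=V\oplus\bigoplus_{j=1}^{26}\Q E_j=V\oplus\bigoplus_\sigma W_\sigma
\end{equation}
in which the product of two different summands is zero. Here $E_j$ is the
pullback to $X$ of the class of the divisor created by the $j$-th subdivision,
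$\sigma$ runs over the six singular cones of $Y$, and $W_\sigma$ is spanned by
the $E_j$ created inside $\sigma$. The divisor classes in $X$ of the new rays
inside $\sigma$ lie in $W_\sigma$; let $L_\sigma$ be the subgroup they
generate. The divisor class in $X$ of an old ray $v_i$ has the form
$x_i+\sum_\sigma\eta_{\sigma,i}$ with $\eta_{\sigma,i}\in W_\sigma$, and
$\eta_{\sigma,i}=0$ unless $v_i\in\sigma$. By Lemma~\ref{blowup}, the space
$W_\sigma$ together with $C$, $P$, $L_\sigma$ and the $\eta_{\sigma,i}$ depends
only on the resolution of $\sigma$, up to automorphisms of $N$. All of this,
and the next lemma, holds for $X'$ too.

\begin{lemm}\label{lattice}
The assignment $x_i\mapsto\eta_{\sigma,i}$ defines a homomorphism
$\psi_\sigma\colon\Lambda\to W_\sigma/L_\sigma$, and
\[
H^2(X)=\Bigl\{\xi+\sum_\sigma\eta_\sigma\ \Big|\ \xi\in\Lambda,\
\eta_\sigma+L_\sigma=\psi_\sigma(\xi)\text{ for all }\sigma\Bigr\}.
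\]
We have $\psi_\sigma(e)=0$ for $\sigma\ne\sigma_\pm$, while
\begin{equation}\label{swap}
\psi_{\sigma_\pm}(re+y\alpha+z\beta)=(y\pm r)\,\eta_{\sigma_\pm,4}+L_{\sigma_\pm}.
\end{equation}
\end{lemm}

\begin{proof}
Suppose $\sum c_ix_i=0$ with integers $c_i$. Then $c_i=\langle u,v_i\rangle$
for a rational linear function $u$, which is integral because $v_1,v_2,v_3$ is
a basis of $N$. The $W_\sigma$-component of the linear relation on $X$ defined
by $u$ shows that $\sum c_i\eta_{\sigma,i}\in L_\sigma$. So $\psi_\sigma$ is
well defined. The description of $H^2(X)$ follows, since this group is
generated by the divisor classes.

The map $\psi_\sigma$ kills $x_i$ when $v_i\notin\sigma$. From
(\ref{classes}) we have
\begin{align*}
e&=-2x_2+26x_4+7x_6=-x_2+2x_3+43x_4\\
&=6x_1+2x_5+3x_6=7x_1+x_2-x_3 .
\end{align*}
These four expressions show that $\psi_\sigma(e)=0$ for $\sigma=135$, $156$,
$234$, $456$ respectively. Both $\psi_{\sigma_+}$ and $\psi_{\sigma_-}$ kill
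$\beta=x_1$, and
\[
e-\alpha=10x_1+3x_2-8x_6,\qquad e+\alpha=8x_1+5x_3+9x_5 .
\]
This proves (\ref{swap}).
\end{proof}

\begin{lemm}\label{homotopy}
There is an isomorphism $\Phi\colon H^2(X)\to H^2(X')$ which preserves $C$ and
preserves $P$ modulo $48$. Hence $X$ and $X'$ are homotopy equivalent.
\end{lemm}

\begin{proof}
Define $\Phi$ over $\Q$ using (\ref{split}). On $V$ it is $\iota$. On
$W_\sigma$ with $\sigma\neq\sigma_\pm$ it is the identity. On the last two
summands it is given by the identifications $W_{\sigma_+}\to W'_{\sigma_-}$ and
$W_{\sigma_-}\to W'_{\sigma_+}$ induced by $\theta$ and $\theta^{-1}$. As
$\theta(v_4)=v_4$, these send $\eta_{\sigma_\pm,4}$ to $\eta'_{\sigma_\mp,4}$.
Since $\iota$ changes the sign of $r$ in (\ref{swap}), Lemma~\ref{lattice}
shows that $\Phi$ maps $H^2(X)$ onto $H^2(X')$.

The map $\Phi$ preserves $C$ on every summand and $P$ on every $W_\sigma$. An
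integral class has $V$-component $re+y\alpha+z\beta$ with $r\in\Z$, and $\Phi$
changes its value under $P$ by $-2rP(e)=-48r$. Toric manifolds are simply
connected, so Proposition~\ref{wall} applies.
\end{proof}

To tell $X$ from $X'$ we must recognize $e$ inside the ring. Define the
\emph{rank} of a rational class $\xi$ of degree two to be the rank of the
bilinear form $(\eta,\zeta)\mapsto\int\xi\eta\zeta$. By (\ref{split}), the
rank of $\xi_0+\sum c_jE_j$, where $\xi_0\in V$, is the rank of $\xi_0$ plus
the number of nonzero $c_j$.

\begin{lemm}\label{flex}
Every nonzero element of $V$ has rank at least two. The elements $\xi\in V$ of
rank two with $C(\xi)=0$ are exactly the nonzero multiples of $e$.
\end{lemm}

\begin{proof}
For $\xi=re+y\alpha+z\beta$ the matrix of the bilinear form on $V$ is
\[
\begin{pmatrix}
y/5-z&r/5&-r\\ r/5&-y/1720&0\\ -r&0&z/14
\end{pmatrix}.
\]
If its three principal $2\times2$ minors vanish, we get in turn $yz=0$, then
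$r=0$, then $y=z=0$. This proves the first statement. Clearly $e$ has rank two
and $C(e)=0$. Conversely, the vanishing of the determinant and of $C(\xi)$
means that
\[
r^2(70y-344z)=yz(y-5z),\qquad 7224\,r^2(y-5z)=7y^3-860z^3 .
\]
Hence $(7y^3-860z^3)(70y-344z)=7224\,yz(y-5z)^2$, that is,
\[
490y^4-9632y^3z+72240y^2z^2-240800yz^3+295840z^4=0 .
\]
Modulo $11$ the left side is $6y^4+4y^3z+3y^2z^2+yz^3+6z^4$. Its value at
$(1,0)$ is $6$, and its values at $(y,1)$ for $y=0,1,\dots,10$ are
\[
6,\ 9,\ 5,\ 3,\ 2,\ 2,\ 4,\ 10,\ 1,\ 3,\ 10 .
\]
So the only rational solution is $y=z=0$.
\end{proof}

\begin{lemm}\label{distinct}
No graded ring isomorphism $H^*(X)\to H^*(X')$ sends $p_1(X)$ to $p_1(X')$.
\end{lemm}

\begin{proof}
Suppose there is one, and let $f$ be its part of degree two. It multiplies $C$
and $P$ by the same sign. Replacing $f$ by $-f$ if necessary, we may assume
that it preserves both.

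By Lemma~\ref{flex}, the classes of rank one are the nonzero multiples of the
$E_j$. So $f$ maps the lines $\Q E_j$ bijectively to the lines $\Q E'_j$.
Therefore $f$ preserves $V$, which consists of the classes whose product with
every $E_j$ is zero. By Lemma~\ref{flex} again, $f(e)$ is a multiple of $e$.
Since $P(e)\ne0$, we get $f(e)=e$.

Let $E_*$ and $E'_*$ be the classes created by the first subdivisions of
$\mathcal B$ and $\theta(\mathcal B)$. These are the only subdivisions of type
$\frac15(3,1,4)$ in $X$ and $X'$. By Lemma~\ref{blowup},
\[
\frac{P(E_j)^3}{C(E_j)}=\frac{(k^2+a_1^2+a_2^2+a_3^2)^3}{(ka_1a_2a_3)^2},
\]
and this number depends only on the line $\Q E_j$. By (\ref{table}), its
numerator in lowest terms is divisible by $17$ exactly when $E_j=E_*$. The same
holds in $X'$. So $f(E_*)$ is a multiple of $E'_*$, and $f(E_*)=E'_*$ because
$P(E_*)=P(E'_*)\ne0$.

By Lemma~\ref{lattice} there is a class $\xi\in H^2(X)$ whose $V$-component is
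$e$. We have shown that $f(\xi)$ has $V$-component $e$ too, and that the
coefficient of $E'_*$ in $f(\xi)$ equals the coefficient of $E_*$ in $\xi$.
Now by Lemma~\ref{blowup} and (\ref{special}), the coefficient of $E_*$ is an
integer in every element of $L_{\sigma_+}$ and is $-\frac15$ in
$\eta_{\sigma_+,4}$. The same holds for $E'_*$, $L'_{\sigma_-}$ and
$\eta'_{\sigma_-,4}$. So (\ref{swap}) shows that, modulo $\Z$, the coefficient
of $E_*$ in $\xi$ is $-\frac15$ and the coefficient of $E'_*$ in $f(\xi)$ is
$+\frac15$. This is a contradiction.
\end{proof}

To finish the proof of Theorem~\ref{counter}, put $B=(\C P^1)^{n-3}$. The
projective toric manifolds $X\times B$ and $X'\times B$ are homotopy
equivalent by Lemma~\ref{homotopy}.

We claim that $\xi^2=0$ implies $\xi=0$ in $H^2(X;\Q)$. Multiplying by the
$E_j$ shows that $\xi\in V$. Moreover $C(\xi)=0$, and $\xi$ lies in the kernel
of its own bilinear form. So $\xi$ is a multiple of $e$ by Lemma~\ref{flex},
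and the claim follows from $e^2\ne0$. Hence the classes in $H^2(X\times B)$
with square zero span $H^2(B)$, and the ideal they generate is the kernel of
the restriction $H^*(X\times B)\to H^*(X)$. The same holds for $X'$. A graded
ring isomorphism $H^*(X\times B)\to H^*(X'\times B)$ preserving $p_1$ would
therefore induce one from $H^*(X)$ to $H^*(X')$, contrary to
Lemma~\ref{distinct}.

Finally, homeomorphisms preserve rational Pontryagin classes \cite{novi65},
and our cohomology groups are torsion free. So $X\times B$ and $X'\times B$ are
not homeomorphic. This proves Theorem~\ref{counter}.

\section{Proof of Theorem~\ref{three}}

We return to arbitrary toric manifolds and circles, and to the notation of
Section 2.

\begin{lemm}\label{ann}
For a face $Z=X_I$, the annihilator of $J_Z$ in $H^*_S(X)$ is generated by the
nonzero class $\tau_Z=\prod_{i\in I}\tau_i$.
\end{lemm}

\begin{proof}
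The class $\tau_Z$ is the equivariant Poincar\'e dual of $Z$. So $\tau_ZJ_Z=0$
and $\int_X\tau_Z\eta=\int_Z\eta|Z$, and $\tau_Z\neq0$ because restriction to
$Z$ is surjective. The $\Z[t]$-valued pairings on $H^*_S(X)$ and $H^*_S(Z)$
given by integration are perfect, because they are graded and are perfect
modulo $t$. If $\xi J_Z=0$, the functional $\eta\mapsto\int_X\xi\eta$ factors
through $H^*_S(Z)$. So for some $\zeta\in H^*_S(X)$ it equals
$\eta\mapsto\int_Z(\zeta\eta)|Z=\int_X\tau_Z\zeta\eta$. Hence
$\xi=\tau_Z\zeta$.
\end{proof}

\begin{prop}\label{pont}
Let $f\colon H^*_S(X)\to H^*_{S'}(X')$ be a graded ring isomorphism with
$f(t)=t$. If every component of $X^S$ has complex dimension at most two, then
$f$ preserves the total equivariant Pontryagin class.
\end{prop}

\begin{proof}
Let $F$ be a component of $X^S$. By Lemma~\ref{comp}, $f$ induces an
isomorphism $f_F\colon H^*(F)[t]\to H^*(F')[t]$. The subring $H^*(F)$ is
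generated by the nilpotent elements of degree two, so $f_F$ maps it onto
$H^*(F')$. Thus $f_F$ acts on polynomials in $t$ coefficient by coefficient.
It preserves the Pontryagin class of $F$, by the signature theorem. By
Proposition~\ref{standard}(2), it remains to show that $f_F$ preserves the
equivariant Pontryagin class of the normal bundle of $F$.

Choose points $q\in F$ and $q'\in F'$ fixed by the tori, and let $\ell\ge0$.
The ideal $J_{F_\ell(q)}$ is the intersection of the $J_G$ over the components
$G$ of $X^S$ which lie in $F_\ell(q)$. By Lemmas~\ref{gcd} and~\ref{comp}, $f$
maps it onto $J_{F_\ell(q')}$. So $f(\tau_{F_\ell(q)})=\pm\tau_{F_\ell(q')}$ by
Lemma~\ref{ann}. Restricting to $F$, we see that $f_F$ preserves up to sign the
class
\[
R_\ell=\prod_{i\in I(q),\ \ell\nmid w_{q,i}}(w_{q,i}t+x_i|F).
\]
For $\ell\ge1$ put
\[
Q_\ell(t)=\prod_{i\in I(q),\ |w_{q,i}|=\ell}\bigl(\ell t+\sgn(w_{q,i})\,x_i|F\bigr).
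\]
Then $Q_\ell=1$ for large $\ell$, and $R_0=\pm R_\ell\prod_{k\ge1}Q_{k\ell}$.
None of these classes is a zero divisor, so downward induction on $\ell$ gives
$f_F(Q_\ell)=\pm Q'_\ell$. The equivariant Pontryagin class of the normal
bundle is
\[
\prod_{w_{q,i}\ne0}\bigl(1+(w_{q,i}t+x_i|F)^2\bigr)
=\prod_{\ell\ge1}Q_\ell\Bigl(t+\frac{\sqrt{-1}}\ell\Bigr)
Q_\ell\Bigl(t-\frac{\sqrt{-1}}\ell\Bigr),
\]
so it is preserved.
\end{proof}

In complex dimension three the hypothesis on $X^S$ always holds. Reducing
modulo $t$, we obtain a graded ring isomorphism $H^*(X)\to H^*(X')$ which
preserves $p_1$. After a change of sign if necessary, its part of degree two
preserves $C$ and $P$. Theorem~\ref{three} now follows from
Proposition~\ref{wall}.

\begin{rema}
Theorem~\ref{three} fails in every higher dimension, and the bound two in
Proposition~\ref{pont} cannot be raised. To see this, let the circle act on the
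manifolds $X\times B$ and $X'\times B$ of Section 5 through $B$ alone, with
isolated fixed points on $B$.
\end{rema}

\section{Quasitoric manifolds}

A \emph{quasitoric manifold} \cite{da-ja91} is a closed smooth $2n$-manifold
with a locally standard action of $(S^1)^n$ whose orbit space is a simple
polytope. Projective toric manifolds are examples. In real dimension six,
cohomological rigidity holds over Pogorelov polytopes \cite{bempp17}, but
Theorem~\ref{counter} shows that it fails in general. The failure is in fact
unbounded.

\begin{theo}\label{quasi}
For every $k\ge1$ there are $k+1$ quasitoric manifolds of real dimension six
which are homotopy equivalent and pairwise non-homeomorphic.
\end{theo}

\begin{proof}
Let $X$ and $X'$ be the threefolds of Section 5. For $0\le j\le k$ let $M_j$ be
the connected sum of $j$ copies of $X$ and $k-j$ copies of $X'$. The sum can be
formed at fixed points, so $M_j$ is quasitoric \cite[Section 1]{da-ja91}.
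Orientations cause no ambiguity, because complex conjugation reverses the
orientations of $X$ and $X'$. The group $H^2(M_j)$ with its forms $C$ and $P$
is the direct sum of those of the summands. So the $M_j$ are homotopy
equivalent, by Lemma~\ref{homotopy} and Proposition~\ref{wall}.

A homeomorphism between $M_j$ and $M_{j'}$ gives an isomorphism $f$ of the
second cohomology groups which preserves $C$ and $P$. As in
Lemma~\ref{distinct}, $f$ permutes the lines of rank one, permutes the $k$
copies of $E_*$ and $E'_*$, and preserves $V^{\oplus k}$. By Lemma~\ref{flex},
an element of rank two in $V^{\oplus k}$ lies in one summand, so $f$ also
permutes the $k$ copies of $e$. Take an integral class whose component in
$V^{\oplus k}$ is one copy of $e$, and add up its coefficients of the copies of
$E_*$ and $E'_*$. Modulo $\Z$ the sum is $-\frac15$ if that copy of $e$ comes
from $X$, and $+\frac15$ if it comes from $X'$. Hence $j=j'$.
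\end{proof}

Toric manifolds are not closed under connected sum, and we do not know whether
the number of homeomorphism types of toric threefolds with a given cohomology
ring is bounded.

\begin{rema}
Theorem~\ref{main}(1) and Theorem~\ref{three} hold for quasitoric manifolds as
well. After the characteristic submanifolds are oriented, the facts recalled in
Section 2 are supplied by \cite{da-ja91}, and the quotient model used in
Section 3 is \cite[Proposition 1.8]{da-ja91}. For Lemma~\ref{conn}, take a
linear function on the polytope whose minimum is attained exactly on the given
facet. Every vertex outside the facet is joined by an increasing edge path to
the face where the function is maximal, and the graph of that face is
connected. The other arguments are unchanged.
\end{rema}

\begin{thebibliography}{99}

\bibitem{bempp17}
V.~M. Buchstaber, N.~Yu. Erokhovets, M.~Masuda, T.~E. Panov and S.~Park,
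\emph{Cohomological rigidity of manifolds defined by $3$-dimensional
polytopes}, Russian Math. Surveys 72 (2017), 199--256.

\bibitem{choi26}
S.~Choi, \emph{Cohomological rigidity of smooth toric Fano fourfolds},
arXiv:2608.17233.

\bibitem{chj25}
S.~Choi, T.~Hwang and H.~Jang, \emph{Strong cohomological rigidity of Bott
manifolds}, Adv. Math. (2025).

\bibitem{cls11}
D.~A. Cox, J.~B. Little and H.~K. Schenck, \emph{Toric Varieties}, Grad. Stud.
Math. 124, Amer. Math. Soc., 2011.

\bibitem{da-ja91}
M.~W. Davis and T.~Januszkiewicz, \emph{Convex polytopes, Coxeter orbifolds
and torus actions}, Duke Math. J. 62 (1991), 417--451.

\bibitem{fran10}
M.~Franz, \emph{Describing toric varieties and their equivariant cohomology},
Colloq. Math. 121 (2010), 1--16.

\bibitem{fr-ya19}
M.~Franz and H.~Yamanaka, \emph{Graph equivariant cohomological rigidity for
GKM graphs}, Proc. Japan Acad. Ser. A Math. Sci. 95 (2019), 107--110.

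\bibitem{fgil26}
X.~Fu, T.~Gong, S.~O. Ivanov and Y.~Li, \emph{Cohomological non-rigidity of
toric manifolds}, arXiv:2609.39707.

\bibitem{hkm22}
A.~Higashitani, K.~Kurimoto and M.~Masuda, \emph{Cohomological rigidity for
toric Fano manifolds of small dimensions or large Picard numbers}, Osaka J.
Math. 59 (2022), 177--215.

\bibitem{hkt24}
T.~S. Holm, L.~Kessler and S.~Tolman, \emph{Equivariant cohomological rigidity
for four-dimensional Hamiltonian $S^1$-manifolds}, arXiv:2412.14310.

\bibitem{hsia75}
W.~Y. Hsiang, \emph{Cohomology Theory of Topological Transformation Groups},
Springer, 1975.

\bibitem{jupp73}
P.~E. Jupp, \emph{Classification of certain $6$-manifolds}, Proc. Cambridge
Philos. Soc. 73 (1973), 293--300.

\bibitem{masu08}
M.~Masuda, \emph{Equivariant cohomology distinguishes toric manifolds}, Adv.
Math. 218 (2008), 2005--2012; arXiv:math/0703330.

\bibitem{ma-su08}
M.~Masuda and D.~Y. Suh, \emph{Classification problems of toric manifolds via
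topology}, in: Toric Topology, Contemp. Math. 460, Amer. Math. Soc., 2008,
273--286; arXiv:0709.4579.

\bibitem{novi65}
S.~P. Novikov, \emph{Topological invariance of rational Pontrjagin classes},
Dokl. Akad. Nauk SSSR 163 (1965), 298--300.

\bibitem{ok-va95}
Ch.~Okonek and A.~Van de Ven, \emph{Cubic forms and complex $3$-folds},
Enseign. Math. (2) 41 (1995), 297--333.

\bibitem{wall66}
C.~T.~C. Wall, \emph{Classification problems in differential topology. V. On
certain $6$-manifolds}, Invent. Math. 1 (1966), 355--374.

\bibitem{zubr88}
A.~V. \v Zubr, \emph{Classification of simply-connected topological
$6$-manifolds}, in: Topology and Geometry, Rohlin Seminar, Lecture Notes in
Math. 1346, Springer, 1988, 325--339.

\end{thebibliography}

\end{document}
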